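\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{problem}[thm]{Problem}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bP}{\mathbb P}
\newcommand{\bF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\hE}{\widehat{\mathcal E}}
\newcommand{\hA}{\widehat{\mathcal A}}
\newcommand{\hK}{\widehat{\mathcal K}}
\newcommand{\kk}{\mathsf k}
\newcommand{\gl}{\mathfrak{gl}}
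\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\vth}{\vartheta}
\newcommand{\pa}{\partial}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[The codimension-three theorem to finite order]{Formal and finite order versions of the codimension-three theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

In this paper we show that the codimension-three theorem for regular holonomic systems requires much less than a system as its input. Away from the removed set, the symbols which define the system need not satisfy any growth condition, and only finitely many of their homogeneous terms have to be given. The output is still a convergent regular holonomic system, defined across that set.

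Let $X$ be a complex manifold, $U$ an open subset of $\bP^*X$, and $\La\subset U$ a closed reduced Legendrian subvariety. We write $\cE_X$ for the ring of microdifferential operators and $\hE_X$ for its formal version. A \emph{lattice} of a coherent $\cE_X$-module is a coherent $\cE_X(0)$-submodule $\cN$ which generates it, and we set $\cN(-k)=\cE_X(-k)\cN$. A holonomic module supported on $\La$ is \emph{regular} if it locally has a lattice for which $\cN/\cN(-1)$ is an $\cO_\La$-module. Let $\Per_\La(U)$ be the category of such modules. It is equivalent to the category of microlocal perverse sheaves on $\La$; see \cite{W,CKNS}. Let $\widehat{\Per}_\La(U)$ be the corresponding category of $\hE_X$-modules.

Kashiwara and Vilonen \cite{KV} proved that $\Per_\La(U)\to\Per_\La(U\setminus Y)$ is an equivalence whenever $Y\subset\La$ is closed analytic of codimension at least three. They also proved an extension theorem for $\hE_X$-modules, and Petit \cite{P} proved one for DQ-modules. In these last two results the extension is only formal. Our first theorem removes the growth condition from the hypothesis while keeping it in the conclusion.

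\begin{thm}\label{formal}
Let $Y\subset\La$ be a closed analytic subset of codimension at least three. Then
\[
\Per_\La(U)\longrightarrow\widehat{\Per}_\La(U\setminus Y),\qquad
\cM\longmapsto(\hE_X\otimes_{\cE_X}\cM)|_{U\setminus Y},
\]
is an equivalence of categories.
\end{thm}

What has to be added to \cite{KV} is the case $Y=\emptyset$, which is Conjecture 9.2 of that paper.

We now turn to data of finite order. Let $\cF$ be a torsion free coherent $\cO_\La$-module. A \emph{$k$-jet with symbol $\cF$} is a coherent $\cE_X(0)/\cE_X(-k)$-module $N$ with $N/N(-1)=\cF$, such that $\cO(-j)\otimes\cF\to N(-j)/N(-j-1)$ is bijective for $0\le j<k$. The \emph{orders} of a lattice in the sense of \cite{KK1} are the eigenvalues on $\cF$ of a normalized Euler operator at the smooth points of $\La$. This definition applies equally to a $k$-jet with $k\ge3$.

\begin{thm}\label{finite}
Let $Y\subset\La$ be a closed analytic subset of codimension at least three, $\cF$ a torsion free coherent $\cO_\La$-module, $U'\Subset U$ an open subset, and $C>0$. There is an integer $c$ with the following property.

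Let $l\ge c$, and let $N$ be an $(l+c)$-jet on $U\setminus Y$ with symbol $\cF$ whose orders have real parts in $[-C,C]$. Then there are $\cM\in\Per_\La(U')$, a lattice $\cN$ of $\cM$, and an isomorphism
\[
\cN/\cN(-l)\simeq N/N(-l)\qquad\text{on }U'\setminus(Y\cup Y_1).
\]
Here $Y_1$ is a closed analytic subset of $(\La\cap U')\setminus Y$ of codimension at least three, and it is empty if $\cF$ is Cohen--Macaulay outside $Y$. Any two such modules $\cM$ are related by a unique isomorphism which generically respects the lattices and the given identifications modulo $\cE_X(1-l)$.
\end{thm}

Thus all obstructions beyond a fixed order vanish, once we allow the last $c$ terms to be corrected. If the orders are normalized to have real parts in a fixed unit interval, as for the canonical lattices of \cite{KK1}, then $c$ depends on the jet only through $\cF$. The sheaf $\cF$ is assumed to be given across $Y$. This is no restriction when it satisfies Serre's condition $S_2$ outside $Y$, by the theorem of Trautmann, Frisch--Guenot and Siu \cite[Theorem 1.7]{KV}.

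Some bound on the orders is necessary. On $X=\C$, the two modules
\[
\pa_tt\,e_1=0,\qquad \pa_tt\,e_2=ne_2+a\,\pa_t^{-n}e_1\qquad(a=0,1)
\]
have the same $n$-jet and are not isomorphic. Regularity is necessary too.

\begin{thm}\label{irregular}
There is a holonomic $\hE_{\C^2}$-module near a point $p\in\bP^*\C^2$ which is not the formalization of a coherent $\cE_{\C^2}$-module on any neighborhood of $p$.
\end{thm}

For smooth $\La$ the first two theorems reflect the description of regular holonomic modules by twisted local systems \cite{K1}. Full faithfulness of formalization, and finite determinacy of a module already known to exist, go back to Kashiwara and Kawai \cite[Chapter VI]{KK1}. Our concern is existence along the singularities of $\La$.

To prove convergence we use Birkhoff factorization with parameters, as in Malgrange \cite{M1}, to attach to a formal module a connection which is algebraic in one variable. On a line, this connection gives a formal solution of the Schlesinger equations at a collision of poles, and we show that this solution converges. A related convergence theorem, for semisimple formal Frobenius manifolds, is due to Cotti \cite{Co}. The passage to finite order uses ultraproducts, following the approach of \cite{BDLD} to strong approximation. An obstruction of high order would produce an exponent which the monodromy theorem forbids. This takes care of codimensions one and two, and we then apply the extension theorem of \cite{KV}.

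In section~\ref{sec:red} we translate the problem into one about lattices with connection and state two local theorems. The main theorems are deduced from these in section~\ref{sec:main}. The first local theorem is proved in sections~\ref{sec:one} and~\ref{sec:several}, and the second in sections~\ref{sec:exp} and~\ref{sec:jets}. Section~\ref{sec:irr} contains the proof of Theorem~\ref{irregular}, and section~\ref{sec:open} lists what remains open.

\section{Reduction to lattices with connection}\label{sec:red}

\subsection{The local situation}
After a quantized contact transformation we may work near $p=(0;dt)$ in coordinates $(x_1,\dots,x_d,t)$, with $\La$ finite over a polydisc $B\subset\C^d$ under $\rho(x,t;\xi)=x$; see \cite[\S5.1]{KV}. Then $\La$ is the conormal variety of $f=0$, for a reduced Weierstrass polynomial $f\in\cO(B)[t]$. We put
\[
\tau=\pa_t,\qquad\hbar=\tau^{-1},\qquad T=t,\qquad D_i=\hbar\pa_i .
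\]
The operator $T$ commutes with $\cO_B$, the $D_i$ commute with $\hbar$ and with each other, and
\begin{equation}\label{rel}
[T,\hbar]=\hbar^2,\qquad[T,D_i]=\hbar D_i,\qquad[D_i,a]=\hbar\,\pa_ia\quad(a\in\cO_B).
\end{equation}
Let $\hA=\cO_B[[\hbar]]$. Let $\cA$ be its subring of series $\sum a_n\hbar^n$ with $|a_n|\le C^{n+1}n!$ locally, for some $C$. Set $\cK=\cA[\tau]$ and $\hK=\hA[\tau]$. We use the following known facts.

\begin{enumerate}
\item[(F1)] The functor $\rho_*$ identifies coherent $\hE_X(0)$-modules with support finite over $B$ with coherent $\hA$-modules $N$ carrying operators $T,D_i$ as above. This is compatible with inverting $\hbar$, and $N[\tau]$ is locally free over $\hK$. The same holds in the convergent case \cite[\S4]{KV}.
\item[(F2)] The lattices of a coherent $\cK$-module correspond bijectively to those of its formalization, with the same reductions modulo powers of $\hbar$ \cite[Lemma 5.2]{KV}.
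\item[(F3)] A reflexive coherent $\hA$-module on the complement of an analytic set of codimension at least three has coherent direct image \cite[Theorem 1.6]{KV}.
\item[(F4)] Morphisms of holonomic modules extend uniquely across codimension two \cite[\S2]{KV}. Formalization is fully faithful on regular holonomic modules \cite[Theorem 6.1.3]{KK1}, \cite[Proposition 9.1]{KV}.
\end{enumerate}

\subsection{Lattices and their orders}
Let $R$ be $\cO_B$ or a ring with commuting derivations $\pa_i$, and let $f\in R[t]$ be monic. An \emph{$f$-lattice} over $R$ is a coherent, respectively finitely generated and complete, $R[[\hbar]]$-module $N$ without $\hbar$-torsion, with operators $T,D_i$ as above, such that
\begin{equation}\label{reg}
f(T)=0\quad\text{and}\quad f_t(T)D_i=(\pa_if)(T)\qquad\text{on }N/\hbar N.
\end{equation}
These relations then hold on every $\hbar^jN/\hbar^{j+1}N$. A regular holonomic module has an $f$-lattice, since the corresponding functions vanish on $\La$. On $N[\tau]$ the operators $\vth=\tau T$ and $\pa_i=\tau D_i$ form an integrable connection, with $\vth$ lying over $\hbar\pa_\hbar$.

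The $f$-adic completion of $R[t]$ acts on $N$. Its idempotents have zero derivatives, so they commute with $\tau$ and $\pa_i$. Hence a factorization of $f$ into comaximal monic factors splits $N$.

In particular, if the discriminant of $f$ is invertible, then $N=\bigoplus N_a$ after adjoining the roots $a$ of $f$. The operators
\[
\Theta=\tau(T-a),\qquad\pa_i+\tau\,\pa_ia
\]
preserve $N_a$ and commute. So $N_a/\hbar N_a$ has a connection, and the eigenvalues of $\Theta$ on it are constant. We call them the \emph{orders} of $N$. The same applies to $k$-jets with $k\ge3$. Up to sign, these numbers differ from the orders in the introduction by constants independent of $N$, because two Euler operators differ by an operator acting on $\cF$ as a function. We write $\kappa$ for the $\Q$-span of $1$ and the orders.

Suppose that $R$ is a power series ring over a field and that $N/\hbar N$ is torsion free. Then $\End(N)$, with the commutator action, is a lattice for the reduced polynomial whose roots are the differences of the roots of $f$. Indeed, its reduction embeds in $\End(N/\hbar N)$, so \eqref{reg} can be checked generically. Its orders are differences of orders of $N$.

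On homomorphisms we will often use the $R$-linear operator
\[
L_ju=Tu-uT+j\hbar u .
\]

\begin{lem}\label{generic}
Assume that the discriminant of $f$ is invertible in $R$. Let $N,N'$ be finitely generated projective $R[[\hbar]]$-modules with operators $T$ such that $f(T)\equiv0$ modulo $\hbar$, and such that the operators $\Theta$ have constant eigenvalues $\omega$, respectively $\omega'$. If $j+i+\omega'-\omega$ is invertible for all $\omega,\omega'$ and all integers $i\ge0$, then $L_j$ is injective on $\Hom(N,N')$ and its image contains $\hbar\Hom(N,N')$.
\end{lem}

\begin{proof}
We may make a finite \'etale extension which splits $f$. On $\Hom(N_a,N'_{a'})$ with $a\ne a'$, the operator $L_j$ is congruent to the unit $a'-a$. If $a=a'$, then $\tau L_j$ acts on the $i$-th graded piece as the invertible operator $j+i+\Theta'-\Theta$.
\end{proof}

\subsection{The local theorems}

\begin{thm}\label{poly}
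Let $N$ be an $f$-lattice on $B$. Near $0$, the module $N[\tau]$ has a $\hK$-basis in which the matrices of $T$ and of the $D_i$ are Laurent polynomials in $\hbar$ with holomorphic coefficients.
\end{thm}

Now fix a torsion free coherent $\cO_B$-module $F$ with commuting endomorphisms $T,D_i$ satisfying \eqref{reg}, and an analytic set $Y'\subset B$ of codimension at least three. In this setting a $k$-jet is a coherent $\cO[\hbar]/\hbar^k$-module $N$ on $B\setminus Y'$, flat over $\C[\hbar]/\hbar^k$, with operators $T,D_i$ and with $N/\hbar N=F$. We write $N_w=N/\hbar^wN$ for integers $w$.

\begin{thm}\label{local}
Given $C>0$, there are a neighborhood $B^0$ of $0$ and an integer $c$ such that the following holds for $l\ge c$ and for every $(l+c)$-jet $N$ whose orders have real parts in $[-C,C]$.
\begin{enumerate}
\item[(i)] There is a reflexive $f$-lattice $M$ on $B^0$ with $M_l\simeq N_l$ outside $Y'$ and an analytic subset of $B^0\setminus Y'$ of codimension at least three.
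\item[(ii)] There is an analytic set $Z\supset Y'$ of codimension at least two with this property. Two $f$-lattices on an open subset of $B^0\setminus Z$, whose reductions modulo $\hbar^l$ are identified with $N_l$, are related by a unique isomorphism which is the identity modulo $\hbar^{l-1}$.
\end{enumerate}
\end{thm}

\section{Proof of the main theorems}\label{sec:main}

\subsection{The formal version}
By \cite[Theorem 1.1]{KV} it suffices to prove Theorem~\ref{formal} for $Y=\emptyset$. By (F4) it suffices to prove local essential surjectivity.

Let $N$ be the direct image of a lattice whose reduction is an $\cO_\La$-module. Let $V^c$ be the $\cK$-span of the basis in Theorem~\ref{poly}. It is stable under $T$ and the $D_i$. By (F2), $V^c\cap N$ is a stable $\cA$-lattice with the same reduction as $N$. By (F1), $V^c$ comes from a regular holonomic $\cE_X$-module, whose formalization is the given module. \qed

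\subsection{The finite order version}
Cover $\La\cap\overline{U'}$ by finitely many of the neighborhoods in Theorem~\ref{local}. Take $c$ larger than all the corresponding constants, and apply (i) with $l+1$ in place of $l$.

On an overlap, (ii) gives a unique isomorphism between the local solutions which is the identity modulo $\cE_X(-l)$, at first outside codimension two. Note that (ii) can be used at a single point of $\La$: the direct image splits according to the points of a fibre of $\rho$, and we can take equal lattices at the other points. By (F4) and reflexivity, the isomorphisms extend to the whole overlap and preserve the lattices. They satisfy the cocycle condition by uniqueness.

We obtain a formal module on $U'$ with a lattice. The reduction of this lattice is torsion free and generically equal to $\cF$, so it is an $\cO_\La$-module. Theorem~\ref{formal} and (F2) now give $\cM$ and $\cN$. Uniqueness follows from (ii) and (F4).

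Outside $Y$, the two truncations in Theorem~\ref{finite} are locally torsion free $\cO_B$-modules with the same double dual. The set $Y_1$ where they differ is therefore analytic, of codimension at least three.

Suppose that $\cF$ is Cohen--Macaulay, so that it is free over $\cO_B$. On a polydisc minus an analytic set of codimension at least three we have $H^1(\cO)=0$, by Scheja's theorem. So a basis of $\cF$ lifts, order by order, to a basis of the formal lattice outside that set. By reflexivity the lattice is free, and $Y_1=\emptyset$. \qed

\section{Convergence in one variable}\label{sec:one}

\subsection{The polynomial model}
Let $R=\C[[x_1,\dots,x_d]]$ and $R^c=\C\{x\}$. Let $f\in R^c[t]$ be a reduced Weierstrass polynomial, $N$ an $f$-lattice over $R$, and $V=N[\tau]$.

The Fitting ideals of $V$ are stable under the $\pa_i$. A nonzero ideal of $R((\hbar))$ with this property is the unit ideal, since differentiation turns the lowest coefficient of a nonzero element into a unit. So $V$ is projective. It is then free, by the theorem of Popescu and Bhatwadekar--Rao recalled in \cite[\S4]{KV}.

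Let $e$ be a basis of $V$, written as a row of length $r$. Every connection over $\C((\hbar))$ extends to $\C^\times$ with a regular singularity at $\tau=0$ \cite{Ka2}. After multiplying $e$ by an element of $GL_r(\C((\hbar)))$, we may therefore assume that the matrix $\mathsf C(\tau)$ of $\vth$ at $x=0$ is polynomial in $\tau$.

Let $\Psi\in GL_r(\C((\hbar))[[x]])$ be such that $\Psi(0)=1$ and $\psi=e\Psi$ is killed by the $\pa_i$. In the basis $\psi$ the matrix of $\vth$ is $\mathsf C(\tau)$. Induction on the degree in $x$ gives a unique factorization
\[
\Psi=gq,\qquad g\in GL_r(R[[\hbar]]),\quad q\in1+\tau\,\gl_r(\C[\tau])[[x]],\quad g|_{x=0}=q|_{x=0}=1.
\]
Put $\ep=eg=\psi q^{-1}$. The matrices of $\vth$ and $\pa_i$ in the basis $\ep$ have entries in $R((\hbar))\cap\C[\tau][[x]]=R[\tau]$. We define
\[
G=R[\hbar,\tau]\ep\subset R((\tau))\psi,\qquad\Ga=G\cap N,\qquad\Ga_j=\Ga\cap\hbar^jR[[\tau]]\psi .
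\]
Then $G=\Ga[\tau]$, we have $\Ga/\hbar^j\Ga=N/\hbar^jN$, and each $\Ga_j$ is finite over $R$. We call an element of $G$ \emph{convergent} if every coefficient of its expansion in $R((\tau))\psi$ is a convergent series in $x$.

Adding a rational multiple of $\hbar$ to $T$ changes none of $g$, $\Ga$, $\kappa$. So we may assume that $\mathsf C(0)$ has no integer eigenvalue. Then $T$ raises the degree in $\hbar$ by one, and it is bijective on the graded pieces for this degree. Let $t$ act as $T$ and $\pa_t$ as $\tau$. Together with \eqref{reg}, this gives:
\begin{enumerate}
\item[(a)] $G$ is torsion free over $R[t]$, and $\Ga$ is finite of rank $r$ over $R[t]$. Moreover $\Ga[1/f]=G[1/f]$ is an integrable connection.
\item[(b)] $\Ga$ is stable under $f\pa_t$ and $f_t\pa_i-(\pa_if)\pa_t$.
\item[(c)] $R[[\tau]]\psi$ is a free $R[[1/t]]$-lattice in the completion of $\Ga$ at $t=\infty$. It is stable under the $\pa_i$ and $t\pa_t=\vth-1$.
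\end{enumerate}
We can pull $V$ back to a curve $x=x(s)$ not contained in the discriminant of $f$. The image of $N$ generates an $f(x(s),t)$-lattice, and the formation of $g$, $G$ and $\Ga[1/f]$ commutes with this operation.

\subsection{Regularity on exceptional curves}
In the rest of this section $d=1$, $\kk=\C((x))$, and $\kk^c$ is the field of convergent Laurent series. The statements below are unaffected by a ramification in $x$, so we assume that $f=\prod(t-a_i)$.

By (b) and (c), $\kk\otimes\Ga$ and the lattice at infinity form a vector bundle $\cL$ on $\bP^1_\kk$. Its connection, in both variables, is logarithmic along the $a_i$ and $\infty$. The residue at $a_i$ kills the image of $\hbar\Ga$ in the fibre, and it acts on the quotient $N_{a_i}/\hbar N_{a_i}$ as $\Theta-1$. Its eigenvalues thus lie in $\kappa$.

Let $\cX\to\bP^1_R$ be a sequence of blow-ups over the origin after which $xf=0$ has simple normal crossings. The next lemma is a formal version of Deligne's regularity criterion and of Kashiwara's monodromy theorem. The proof adapts the arguments of Andr\'e and Gabber presented in \cite{An}.

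\begin{lem}\label{exc}
The following are regular, with exponents in $\kappa$:
\begin{enumerate}
\item[(i)] the connection $\Ga[1/f]$ along every exceptional curve of $\cX$;
\item[(ii)] its restriction, at the origin, to $x=0$ or to a curve $t=a(x)$ not contained in $f=0$;
\item[(iii)] the connections $N_{a_i}/\hbar N_{a_i}$ over $\kk$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $E$ be an exceptional curve, with local equation $\pi$. By the Turrittin--Levelt theorem, the completion of the connection at the generic point of $E$ becomes, after a finite extension, a sum of integrable connections $e^\varphi\otimes(\text{regular})$. Let $\sigma_E$ be the largest pole order of the $\varphi$. Put $\Delta=\sum\sigma_EE$, and choose $m>0$ with $m\Delta$ integral.

Over the extension there is a Galois stable lattice which is preserved by $\pi^{\sigma_E}$ times the logarithmic vector fields. We intersect it with the original module. These lattices, together with $\cL$ and with $\Ga$ along the strict transform of $x=0$, define a reflexive, hence locally free, sheaf $\widetilde\cL$ on $\cX$. It is stable under $sP$, for $s\in\cO(-m\Delta)$ and $P$ a logarithmic differential operator of order at most $m$.

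Modulo $\pi$, the operator $s(\pi\pa_\pi)^m$ is $\cO_E$-linear and independent of the coordinates. So it defines a section of $\End(\widetilde\cL|_E)\otimes\cO(m\Delta)$. If $\sigma_E>0$, its generic eigenvalues are the $m$-th powers of the coefficients of $\pi^{-\sigma_E}$ in the $\pi\pa_\pi\varphi$, and these do not all vanish. A coefficient of the characteristic polynomial is then a nonzero section of a positive power of $\cO(m\Delta)|_E$. Hence $\Delta\cdot E\ge0$. It follows that $\Delta^2\ge0$, and $\Delta=0$ by negative definiteness. Thus $\widetilde\cL$ is a logarithmic connection.

Let $\chi\colon\C\to\mathbb R$ be $\Q$-linear and zero on $\kappa$. Let $\chi_E$ be its maximum on the eigenvalues of $\Res_E$, attained at $\alpha$, and let $W\subset\widetilde\cL|_E$ be the generalized eigenbundle of $\alpha$. The residue theorem for $\det W$ reads
\[
-\deg W=\alpha\,(\operatorname{rk}W)\,E^2+\sum_{E'}\tr(\Res_{E'}|W),
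\]
where $E'$ runs over the other components meeting $E$. We apply $\chi$. Since it vanishes on the exponents of the non-exceptional $E'$, the divisor $\sum\chi_EE$ has nonnegative intersection with every exceptional curve. So all $\chi_E\le0$. The same holds for $-\chi$, and (i) follows.

Part (ii) follows by restricting $\widetilde\cL$. For (iii), note that $N_{a_i}/\hbar N_{a_i}$ is a quotient of $\cL|_{t=a_i}$ with the connection $\pa_x+a_i'\pa_t$. Where this section meets the special fibre, $\cX$ has coordinates $x$ and $w=(t-a_i)/x^n$. In these coordinates $x(\pa_x+a_i'\pa_t)$ is the logarithmic field $x\pa_x-nw\pa_w$, and (iii) follows from (i).
\end{proof}

\subsection{The Schlesinger equations}
We need the following form of a theorem of Malgrange \cite{M3}.

\begin{lem}\label{maillet}
Let $\hat y\in\kk^n$ solve $xy'=\Phi(x,y)$, where $\Phi$ is polynomial in $y$ with coefficients in $\kk^c$. If the linearization at $\hat y$ is regular singular, then $\hat y$ converges.
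\end{lem}

\begin{proof}
Every lattice in $\kk^n$ has a convergent basis. So after a linear change over $\kk^c$, the matrix $\pa_y\Phi(x,\hat y)$ has no pole. Let $y_m$ be the truncation of $\hat y$ in degree $m$, and put $y=y_m+x^mv$. For large $m$ the equation becomes $xv'=\Phi_m(x,v)$ with $\Phi_m$ holomorphic. Formal power series solutions of such a Briot--Bouquet system converge.
\end{proof}

\begin{prop}\label{core}
Let $d=1$.
\begin{enumerate}
\item[(i)] Each $\kk\Ga_j$ is spanned by convergent elements.
\item[(ii)] If $N$ and $e$ come from an $f$-lattice on a disc and a $\hK$-basis, then the coefficients of all powers of $\hbar$ in $g$ converge on a common disc.
\end{enumerate}
\end{prop}

\begin{proof}
We first make $\cL$ trivial by a modification at $t=1$, as in Bolibrukh's permutation lemma. Since $f(x,1)$ is a unit, the completion of $\Ga$ along $t=1$ has a horizontal basis $w_1,\dots,w_r$. Put $z=1/(t-1)$, and order the monomials $z^nw_a$ lexicographically. The leading monomials of sections of $\cL$ over $\bP^1_\kk\setminus\{1\}$ are the $z^nw_a$ with $n\ge n_a$, for certain integers $n_a$. By division, these sections form a complement to $\bigoplus z^{n_a-1}\kk[[1/z]]w_a$.

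Let $\cL'$ be the modification of $\cL$ with basis $z^{n_a}w_a$ at $t=1$. Then $\cL'(-1)$ has no cohomology, so $\cL'$ is trivial. It is also logarithmic. In the global basis which agrees with $(z^{n_a}w_a)$ at $z=\infty$, the connection form is
\[
\omega=\sum_iA_i\,d\log(z-b_i),\qquad A_i\in\gl_r(\kk),\quad b_i\in\kk^c .
\]
Its curvature is
\begin{equation}\label{schl}
\sum_i\Bigl(dA_i-\sum_{j\ne i}[A_i,A_j]\,d\log(b_i-b_j)\Bigr)\wedge d\log(z-b_i).
\end{equation}
So the $A_i$ solve the Schlesinger equations.

We claim that the linearized system is regular. It has a trivial subsystem, spanned by the solutions $([A_i,u])_i$ with $u$ constant. The quotient is the first relative logarithmic de Rham cohomology of $\End\cL'$. By \eqref{schl}, the linearized operator sends $\eta=\sum u_i\,d\log(z-b_i)$ to $d\eta+[\omega,\eta]$. So it induces the Gauss--Manin connection on the quotient.

By Lemma~\ref{exc}, $\End\cL'$ extends to a logarithmic connection on $\cX$. As in \cite{Ka1}, the relative logarithmic de Rham cohomology of this extension is a finite $R$-module stable under $x\pa_x$. This proves the claim, and the $A_i$ converge by Lemma~\ref{maillet}.

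Thus $\cL'$ is defined over $\kk^c$. So is $\cL$, which is its unique modification without a pole at $t=1$, and so is $\kk\Ga_j=H^0(\cL(j\infty))$. Each $\tau^i\kk[[\tau]]\psi/\tau^{i'}\kk[[\tau]]\psi$ inherits a $\kk^c$-structure compatible with $\pa_x$. This connection is trivial over $\kk$, hence regular, so its horizontal sections $\tau^n\psi$ are defined over $\kk^c$. Therefore the elements defined over $\kk^c$ are exactly those with convergent expansions. This proves (i).

For (ii), choose a $\kk^c[\hbar]$-basis $\gamma$ of the convergent part of $\kk\otimes\Ga$. Let $A$ be the ring of functions meromorphic near a small closed disc with no pole outside $0$. If the disc is small enough, the $a_i-a_j$ are units of $A$, and we have two free $f$-lattices over $A$. One is generated by the given lattice, and the other is $A[[\hbar]]\gamma$. They become equal over $\kk[[\hbar]]$.

The identification $\phi=\sum\phi_n\hbar^n$ respects the splittings by the roots $a_i$, and on each summand it commutes with $\pa_x+\tau a_i'$. So $\phi_n$ solves a linear differential equation over $A$ whose right side is linear in the preceding coefficients. The homogeneous part is regular at $0$ by Lemma~\ref{exc}(iii). By induction each $\phi_n$ converges, and it continues to the whole punctured open disc.

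It follows that $\kk\otimes(G\cap R[[\hbar]]e)$ is defined over $\kk^c$. By (i), so is $\kk[\tau]\ep$. Their intersection is $\kk\ep$, and $\ep$ is its only basis congruent to $\psi$ modulo $\tau$. Hence $\ep\in\kk^c[\hbar,\tau]\gamma$. This relation involves finitely many convergent series, and together with the statement about $\phi$ it gives (ii).
\end{proof}

\section{Convergence in several variables}\label{sec:several}

We pass to several variables by a uniform version of the classical criterion for convergence along lines.

\begin{lem}\label{lines}
Let $P_{k,m}$, for $k,m\ge0$, be polynomials on $\C^d$ of degree at most $C(m+1)$, and let $\mathbb B$ be a ball. If $\sup_k\limsup_m|P_{k,m}(v)|^{1/m}<\infty$ for almost all $v\in\mathbb B$, then
\[
\sup_k\limsup_m\ \sup_{\mathbb B}|P_{k,m}|^{1/m}<\infty .
\]
\end{lem}

\begin{proof}
Choose $a$ such that the first supremum is less than $a$ on more than half of $\mathbb B$. For each $k$ there is then $C_k$ such that $|P_{k,m}|\le C_ka^m$ for all $m$ on half of $\mathbb B$. By the Remez inequality of \cite{BG}, the supremum of a polynomial $P$ on $\mathbb B$ is at most $C_d^{\deg P}$ times its supremum on any subset of half the measure.
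\end{proof}

\begin{proof}[Proof of Theorem~\ref{poly}]
Take a $\hK$-basis $e$ and construct $g=\sum g_k\hbar^k$ as in section~\ref{sec:one}. By Proposition~\ref{core}(ii), on almost every line through $0$ the $g_k$ have a common radius of convergence. Lemma~\ref{lines}, applied to their homogeneous components, shows that they converge on a common ball. So $\ep=eg$ is a $\hK$-basis near $0$, and it has the required form.
\end{proof}

For the finite order theorem we also need a statement about lattices which are formal in $x$. It rests on a variant of Levi's extension argument.

\begin{lem}\label{ratio}
Let $u,v\in\C[[x_1,x_2]]$ with $v\ne0$. If $u/v$ converges on almost every line through $0$, then it is a quotient of convergent series.
\end{lem}

\begin{proof}
We may assume that $v$ is a Weierstrass polynomial in $x_2$ whose degree $m$ equals its order. Write $v(s,sw)=s^mP(s,w)$ and $u(s,sw)/P=\sum z_j(w)s^j$. Each $P(0,w)^{j+1}z_j$ is a polynomial of degree $O(j+1)$. By Lemma~\ref{lines}, for small $s$ the series converges on a circle $|w|=a$ surrounding the roots of $P(0,w)$.

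Its Laurent coefficients of negative index in $w$ lie in $\C\{s\}$. They satisfy the linear recurrence given by $P$. By faithful flatness they also satisfy one given by a monic $P^c\in\C\{s\}[w]$ of degree $m$. So $P^cu/P\in\C[w][[s]]$.

Put $v^c=x_1^mP^c(x_1,x_2/x_1)$. The Weierstrass remainder of $v^cu$ by $v$ has degree less than $m$ and becomes divisible by $P$, so it vanishes. Thus $v^cu/v$ is a power series, and it converges by Lemma~\ref{lines}.
\end{proof}

\begin{prop}\label{model}
In the setting of section~\ref{sec:one}, let $d\le2$ and let $N/\hbar N$ be torsion free. Let $\Ga^c$ be the module of convergent elements of $\Ga$. Then $R\otimes_{R^c}\Ga^c=\Ga$.
\end{prop}

\begin{proof}
Choose finitely many coefficients of the expansion in $R((\tau))\psi$ which give coordinates on $\operatorname{Frac}(R)\,\Ga_j$, and take the dual basis. On almost every line it restricts to the analogous basis for the restricted lattice. By Proposition~\ref{core}(i) and Lemma~\ref{ratio}, all its coefficients lie in $\operatorname{Frac}(R^c)$.

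Since $V/N$ is torsion free over $R$, the module $\Ga_j$ consists of the $R$-combinations of this basis whose coefficients all lie in $R$. Each of these conditions defines a reflexive submodule, defined over $R^c$. Finitely many conditions suffice, because a descending chain of reflexive modules containing a fixed module of full rank is stationary. The assertion follows by flatness.
\end{proof}

\section{A monodromy theorem for the obstructions}\label{sec:exp}

\begin{prop}\label{exponent}
Let $N$ be as in Proposition~\ref{model}. Let $\lambda\colon V\to\C((\hbar^{1/n}))$ be a nonzero $\C((\hbar))$-linear map, continuous on $N$ for the $(x,\hbar)$-adic topology, with
\[
\lambda\circ\vth=(\hbar\pa_\hbar+\alpha)\circ\lambda,\qquad\alpha\in\C[\hbar^{-1/n}].
\]
Assume either that $\lambda$ kills all the $\pa_iV$, or that $d=1$ and $\lambda$ kills $xV$. Then $\alpha$ is a constant belonging to $\kappa$.
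\end{prop}

\begin{proof}
The module $\Ga^c$ is dense in $N$. Choose $u\in\Ga^c$ such that $\lambda(u)$ has the least valuation $\mu$ which occurs in $\lambda(N)$. Put $\vth'=\hbar\pa_\hbar+\alpha$, and let $\sigma$ be the pole order of $\alpha$. If $\sigma>0$, then $\vth'$ lowers valuations by exactly $\sigma$. Since $T$ is topologically nilpotent on $N$, we have $\sigma<1$.

Suppose first that $\lambda$ kills $xV$. By Lemma~\ref{exc}(ii), $\Ga/x\Ga$ is a lattice at $t=0$ in a regular connection with exponents in $\kappa$. So there is a polynomial $b$ with roots in $\kappa$ such that $b(t\pa_t)$ maps $\Ga/x\Ga$ into $f\cdot(\Ga/x\Ga)\subset\hbar(\Ga/x\Ga)$. Then $b(\vth'-1)\lambda(u)$ has valuation greater than $\mu$. This forces $\sigma=0$ and $b(\mu+\alpha-1)=0$.

Now suppose that $\lambda$ kills the $\pa_iV$. By continuity, $V$ is a module over the ring $\cD$ of differential operators with coefficients in $\C\{x,t\}$. The $\cD$-module $\C\{x,t\}\otimes_{R^c[t]}\Ga^c[\tau]$ maps to $V$. It also embeds in the meromorphic connection $\mathbf M=\C\{x,t\}\otimes\Ga^c[1/f]$.

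By Lemma~\ref{exc}(ii), the restriction of $\mathbf M$ to any curve through $0$, on which $f$ and its discriminant are not identically zero, is regular with exponents in $\kappa$. The same is true along $f=0$ by (b). On a resolution of $tf=0$ we conclude that $\mathbf M$ is regular holonomic, and that the monodromy of its nearby cycles along $t=0$ has eigenvalues in $\exp(2\pi i\kappa)$.

We now use two known relations of the form
\[
b(t\pa_t)u=tP(x,t,\pa_x,t\pa_t)u,\qquad b\ne0 .
\]
By regularity there is one in which $P$ has order at most $\deg b$ \cite{KK2}. By the theorem of Kashiwara and Malgrange \cite{K2,M2} there is one in which the roots of $b$ lie in $\kappa$. Both hold in $V$.

Write $P=\sum(t\pa_t)^ip_i(x,t)$ modulo the $\pa_l\cD$, $1\le l\le d$. Applying $\lambda$ gives
\[
b(\vth'-1)\lambda(u)=\hbar\vth'\sum_i(\vth'-1)^i\lambda(p_iu).
\]
If $\sigma>0$, use the first relation. The left side has valuation $\mu-\sigma\deg b$, and the right side has valuation at least $\mu+1-\sigma-\sigma\deg b$. This is impossible. So $\alpha$ is constant, and the second relation gives $b(\mu+\alpha-1)=0$.
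\end{proof}

\section{The local finite order theorem}\label{sec:jets}

In this section we prove Theorem~\ref{local}.

\subsection{Preliminaries}
Embed $F$ in $\cO^r$ with torsion cokernel. After a linear change of coordinates, the discriminant of $f$ and some element killing the cokernel are, up to units, Weierstrass polynomials in $x_1$. We call the first one $\delta$. Write $B=B_1\times B''$, and put $R=\cO(B)$, $S=\cO(B'')$ and $\bF=\operatorname{Frac}S$.

By Weierstrass division, $F$ comes from a submodule of $S[x_1]^r$, which becomes free over $\bF[x_1]$. So, after shrinking $B$, there are sections $e_1,\dots,e_r$ and a nonzero $h\in S$ with
\[
hF\subset\textstyle\bigoplus\cO e_a\subset F .
\]
Fix a polydisc $B^0\Subset B$ around $0$.

Suppose that the theorem fails. For each $\nu$ choose a counterexample $N^\nu$ of length $k_\nu=l_\nu+\nu$, with $l_\nu\ge\nu$. Fix a nonprincipal ultrafilter. A star denotes an ultrapower, and ``almost all $\nu$'' refers to the ultrafilter. ``Large'' means larger than a constant independent of $\nu$.

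The orders of the $N^\nu$ define finitely many elements of $\C^*$, the ultrapower of $\C$. Let $\kappa\subset\C^*$ be the $\Q$-span of $1$ and these elements. Every element of $\kappa$ has bounded real part. In particular $\kappa$ contains no infinite integer.

Multiplication by $h$ on $F$ factors through $\cO^r$, so it kills $H^1(B\setminus Y',F)$. Hence the $e_a$ lift to compatible bases of the $N^\nu_w[1/h]$, with $h^we_a\in N^\nu_w$. By induction on $w$, the module $N^\nu_w$ and the span of this basis agree up to a power of $h$ depending only on $w$.

So the matrices of $T$ and $D_i$ extend across $Y'$, and each of their coefficients has a pole along $h=0$ of order bounded independently of $\nu$. They define operators on $R^*[1/h][[\hbar]]^r$. These satisfy the commutation relations exactly, since $k_\nu\to\infty$.

\subsection{The linearized equation}

\begin{prop}\label{key}
Let $j$ be an indeterminate. After replacing $h$ by a multiple in $S$, there are integers $c_0,n$ and a monic $b\in\C^*[j]$ with roots in $\kappa$ such that, for every elementary matrix $u$ and $0\le i<n\deg\delta$,
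\begin{equation}\label{ident}
b(j)\hbar^{c_0}x_1^iu\equiv[D_1,v]+L_jv',\qquad
b(j)\hbar^{c_0}\delta^nu\equiv L_jv''\pmod{\hbar^{c_0+1}}
\end{equation}
for some $v,v',v''\in\gl_r(R^*[1/h][\hbar,j])$.
\end{prop}

\begin{proof}
Lemma~\ref{generic}, over $R^*[1/h\delta]$ with the elements of $j+\kappa$ inverted, solves $L_jv''=\hbar u$. Truncating and clearing denominators gives the second congruence for any $c_0\ge1$. It also allows us to absorb an error divisible by a high power of $\delta$, at the cost of a factor $\hbar$ and a shift of $j$. So it suffices to solve the first congruence, with $c_0$ independent of $i$, over the $\delta$-adic completion of $(S^*\otimes_S\bF)[x_1]$. Finitely many denominators from $S$ then occur, and we include them in $h$.

We may extend $\bF$ to a finite extension $\bF'$ which splits $\delta$. The ring $\mathbf S=S^*\otimes_S\bF'$ is a domain, since it embeds in $\bF'^*$. The completion is a product of rings $\mathbf S[[y]]$, where $y$ is $x_1$ minus a root of $\delta$. Over each factor, the endomorphism lattice splits into a summand on which $T$ is invertible and a summand $E$ on which $T$ is topologically nilpotent. On the first summand $L_j$ is invertible. So we only have to treat $E$.

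Let $\mathbf K\subset\operatorname{Frac}\mathbf S$ be a countable field containing $\kappa$ and all the coefficients which occur. The Taylor coefficients of $f$ in $y$ are meromorphic functions on a finite cover of $B''$. Evaluation at a very general point embeds the countable field they generate into $\C$, and it makes $f$ convergent. This embedding extends to $\mathbf K$. Hence Lemma~\ref{exc} and Proposition~\ref{exponent} apply to $E$ after this extension of scalars.

On $E$, write $D_1=\theta+\hbar\nabla_1+\cdots$. The reduction of $E$ and its generically semisimple endomorphism $\theta$ are defined over $\bF'[[y]]$. Write this reduction as $E'\oplus E''$ with $E'=\ker\theta$. Projecting $\nabla_1$ along the image of $\theta$ gives a connection $\overline\nabla$ on $E'[1/y]$. It is the connection of Lemma~\ref{exc}(iii) for the root $0$.

So $b_1(y\overline\nabla)E'\subset yE'$ for some monic $b_1$ with roots in $\kappa$. Choose $m\ge1$ with $b_1(-i)\ne0$ for all integers $i\ge m$. The operator
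\[
\prod_{i=m}^{i_1}\frac{b_1(y\overline\nabla-i)}{b_1(-i)}=1-Q_{i_1}(y\overline\nabla)\,y\overline\nabla
\]
maps $y^mE'$ into $y^{i_1+1}E'$, and $Q_{i_1}$ has coefficients in $\C^*\subset\mathbf S$. Therefore $\overline\nabla$ is injective on $y^mE'$. Moreover, an element of $y^mE'$ over $\mathbf K$ has coefficients in $\mathbf S$ as soon as its image does.

Put $\Sigma=y^m(\tau E'\oplus E'')[[\hbar]]$. Modulo $\hbar$, the map $D_1\colon\Sigma\to E$ is $(u',u'')\mapsto\nabla_1u'+\theta u''$. By what we have just seen, this map is injective and has finite dimensional cokernel over $\mathbf K$. Induction on the power of $\hbar$ also gives:
\begin{equation}\label{integral}
\parbox{0.82\textwidth}{if $v\in\Sigma[\tau]$ and $D_1v$ has coefficients in $\mathbf S$ modulo $\hbar E$, then $v$ has coefficients in $\mathbf S$ modulo $\hbar\Sigma$.}
\end{equation}

Over $\mathbf K$, the module $H=E/D_1\Sigma$ is free of finite rank over $\mathbf K[[\hbar]]$, and $E\to H$ is continuous. There is an exact sequence, compatible with $\vth$,
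\[
(E/y^mE)[\tau]\xrightarrow{\ \pa_y\ }H[\tau]\longrightarrow E[\tau]/\pa_yE[\tau]\longrightarrow0 .
\]
Each exponential factor and each exponent of a connection over $\C((\hbar))$ occurs in a rank one quotient after ramification. So the two cases of Proposition~\ref{exponent} show that the outer terms are regular with exponents in $\kappa$. The same then holds for $H[\tau]$. Thus $b(\vth)H\subset\hbar H$ for some monic $b$ with roots in $\kappa$.

For $u\in E$ with coefficients in $\mathbf S$, we get $b(\vth)u\equiv D_1v$ modulo $\hbar E$, with $v\in\tau^{\deg b}\Sigma$. By \eqref{integral} we may take $v$ with coefficients in $\mathbf S$. Finally, $b(-j)-b(\vth)$ is divisible by $\vth+j=\tau L_j$. Multiplying by $\hbar^{\deg b+1}$ and shifting $j$ gives the first congruence.
\end{proof}

\subsection{Lifting outside codimension two}
The congruences \eqref{ident} are finite in number, so they hold for almost all $\nu$. Fix such a $\nu$, and write $N=N^\nu$ and $k=k_\nu$.

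Let $\Omega=\Omega_1\times\Omega''$ be a small polydisc on which $h\ne0$ and Weierstrass division by $\delta$ is valid. Put $\mathfrak g=\gl_r(\cO(\Omega))[[\hbar]]$. The first congruence is linear over $\cO(\Omega'')$ and the second over $\cO(\Omega)$. Hence
\begin{equation}\label{onto}
\hbar^{c_0}\mathfrak g\subset[D_1,\mathfrak g]+L_j\mathfrak g+\hbar^{c_0+1}\mathfrak g
\end{equation}
for all integers $j$ with $|j|$ large. This depends only on $T$ and $D_1$ modulo $\hbar^{c_0+1}$.

\begin{lem}\label{poles}
Let $(T,D_1)$ and $(T',D_1')$ be holomorphic operators on $\Omega$ which agree with those of $N$ modulo $\hbar^{c_0+1}$. Let $u\in\gl_r(\cO(\Omega)[1/\delta])[[\hbar]]$ and $a\in\{0,1\}$. Assume that $D_1'u-uD_1$ and $T'u-uT-a\hbar u$ are holomorphic, and that $u$ is holomorphic modulo a large power of $\hbar$. Then $u$ is holomorphic.
\end{lem}

\begin{proof}
Write the polar part of $u$ as $\hbar^jo$, with $j$ large. Then $[D_1,o]$ and $L_{j-a}o$ have no pole modulo $\hbar^{c_0+1}$. For $v\in\mathfrak g$, let $\ell(v)$ be the coefficient of $\hbar^{c_0}$ in the sum of the residues of $\tr(ov)\,dx_1$. Integration by parts shows that $\ell$ kills $[D_1,\mathfrak g]$ and $L_{1-c_0-j+a}\mathfrak g$. By \eqref{onto} it kills $\hbar^{c_0}\mathfrak g$. So the leading coefficient of $o$ has no pole, and we conclude by induction on $j$.
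\end{proof}

Lift the matrices of $T$ and $D_i$ arbitrarily to $\mathfrak g$. Suppose that $[T,D_1]-\hbar D_1$ vanishes modulo $\hbar^{j+c_0}$. Adding $\hbar^jv$ to $T$ and $\hbar^jv'$ to $D_1$ changes it by
\[
\hbar^j(L_{j-1}v'-[D_1,v])\pmod{\hbar^{2j}}.
\]
By \eqref{onto} we can make it vanish modulo $\hbar^{j+c_0+1}$. Starting from $j=k-c_0$, we arrive at operators with $[T,D_1]=\hbar D_1$.

By Lemma~\ref{generic}, each remaining $D_i$ has a correction divisible by $\hbar^{k-c_0-1}$, with poles along $\delta=0$, after which $[T,D_i]=\hbar D_i$. The commutators $[D_i,D_{i'}]$ are then killed by $L_{-2}$ and divisible by a large power of $\hbar$. They vanish by the same lemma. By Lemma~\ref{poles} with $a=1$, the corrections are holomorphic. We have obtained an $f$-lattice on $\Omega$.

Now take two $f$-lattices on $\Omega$ which agree with $N$ modulo $\hbar^l$, with $l$ large. By Lemma~\ref{generic} there is a unique $u\equiv1$ modulo $\hbar^{l-1}$, with poles along $\delta=0$, which intertwines the operators $T$. By injectivity it intertwines the $D_i$. By Lemma~\ref{poles} with $a=0$, it is holomorphic.

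Near a point outside $Y'$ where $\delta\ne0$, the sheaf $F$ has a connection and so is free. There Lemma~\ref{generic} alone gives both existence and uniqueness.

This proves (ii) for almost all $\nu$, with exceptional set $Y'\cup\{h=\delta=0\}$. On the complement of this set the local solutions glue to a locally free $f$-lattice $M$, with
\[
M_{k'}\simeq N_{k'},\qquad k'=k-c_0-2 .
\]

\subsection{Extension across codimension two}
Let $Z$ be one of the finitely many components of $\{h=\delta=0\}$ which meet $B^0$. We show that, for almost all $\nu$, the lattice $M$ extends across $Z$ outside codimension three.

Outside codimension three, $F$ has projective dimension at most one. There $N$ is locally the cokernel of an injective matrix $\Phi$ over $\cO[\hbar]/\hbar^k$, lifting a resolution of $F$. Let $\pi$ be the projection from the free module onto $N$.

The ideal of maximal minors of $\Phi$ is stable under the $\hbar\pa_i$, because these derivations act on $N$. Differentiating a minor which is nonzero modulo $\hbar$ shows that this ideal contains $\hbar^m$, with $m$ depending only on $F$. By Cramer's rule there is a map $\iota$ from $N$ to the free module with
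\begin{equation}\label{almost}
\pi\iota=\hbar^m .
\end{equation}

Let $Z_\nu\subset Z\setminus Y'$ be the set of points where $\{h=\delta=0\}$ is smooth, $F$ has projective dimension at most one, and the double $\cO$-dual of $N_{m+1}$ is locally free. It is connected, and its complement in $Z\setminus Y'$ is analytic of codimension at least three in $B$. We work near $Z_\nu$, and write $\jmath$ for the inclusion of the complement of $Z$.

Let $F_i$ be the image of $\jmath_*M_i$ in $\jmath_*F$. These sheaves decrease, and they contain $F$ for $i\le k'$. By \eqref{almost} and Hartogs' theorem, $\hbar^m\jmath_*N_{m+1}\subset N_{m+1}$. Hence $F_{m+1}=F$.

If $F_i=F$ for all $i>m$, then the images of the maps $\jmath_*M_{w+m}\to\jmath_*M_w$ form a compatible system of jets with reduction $F$. They agree with $N_w$ for $w\le k'-m$. Their limit $\jmath_*M$ is coherent by \cite[Proposition 1.2.18]{KS}, and it is reflexive. This is the extension we want.

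So suppose that for almost all $\nu$ there is a last $i$ with $F_i=F$ on $Z_\nu$. Write it as $i=\alpha_\nu+m$, so that $\alpha_\nu\to\infty$. The image $N'$ of $\jmath_*M_{\alpha_\nu+m}$ in $\jmath_*M_{\alpha_\nu}$ is a jet with $N'_w=N_w$ for $w\le k'-m$. For these $w$, the obstruction to lifting its sections to $\jmath_*M_{\alpha_\nu+w}$ is a homomorphism
\[
o\colon N_w\longrightarrow R^1\jmath_*M_w=\cH^2_Z(\cO)\otimes_\cO N_w .
\]
It commutes with the $D_i$, and $L_{\alpha_\nu}o=0$. It vanishes for $w=m$, but not for $w=m+1$. For $w=m+1$ the target is locally a sum of copies of $\cH^2_Z(\cO)$, by the choice of $Z_\nu$. By the identity theorem, $o$ is nonzero modulo $\hbar^{m+1}$ at every stalk along $Z_\nu$.

We claim that
\begin{equation}\label{nonzero}
\iota o\not\equiv0\pmod{\hbar^{2m+1}} .
\end{equation}
Indeed, each value of $o$ has the form $\hbar^mo'=\pi\iota o'$. If \eqref{nonzero} failed, every $\iota o'$ would be divisible by $\hbar^{m+1}$, and so would $o$.

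We now pass to the limit. Choose a very general point $z\in\bigcap Z_\nu$. After renumbering $x_2,\dots,x_d$, the $(x_1,x_2)$-plane $\Pi$ through $z$ is transversal to $Z$. We may assume that $F|_\Pi$ is torsion free, and that \eqref{nonzero} remains true on $\Pi$ for the $\nu$ under consideration.

The ultralimits of the matrices $\Phi$ define a lattice $N^*$ over $\cO_z^*[[\hbar]]$. By \eqref{almost}, $V^*=N^*[\tau]$ is finitely generated projective. The ultralimit of $o$ is an endomorphism of $V^*$ with coefficients in $\cH^2_Z(\cO)_z^*((\hbar))$. Taking the Grothendieck residue on $\Pi$, we set
\[
\lambda(u)=\Res\tr(ou)\in\C^*((\hbar)),\qquad u\in\End(V^*).
\]
By \eqref{nonzero}, $\lambda\ne0$. It kills the images of $\pa_1$ and $\pa_2$. It satisfies $\lambda\vth=(\hbar\pa_\hbar+\alpha)\lambda$, where $\alpha=(\alpha_\nu)$ is an infinite integer. Its valuation is bounded below on $E=\End(N^*)$.

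We next show that $\lambda$ is continuous. For each $w$ and each infinite integer $j$, there is an ordinary integer $K$ with
\begin{equation}\label{cont}
h^KE+\delta^KE\subset\pa_1E[\tau]+(\vth+j)E[\tau]+\hbar^wE .
\end{equation}
To see this, we use two consequences of \eqref{almost}. Endomorphisms of any $N^*/\hbar^iN^*$ lift to $E$ after multiplication by $\hbar^m$. Also, $\hbar^mE$ lies in a finitely generated submodule of $E$.

For $\delta$, apply Lemma~\ref{generic} over $\cO_z^*[1/\delta]$ to these finitely many generators and their relevant multiples by powers of $\hbar$. Truncate the solutions and clear denominators, using the $\cO_z^*$-linearity of $\vth$. For $h$, Weierstrass division and \eqref{ident} give the case $w=1$. The denominators are bounded, and they can be cleared because $h$ commutes with $\pa_1$ and $\vth$. The general case follows by iteration, as $\hbar(\vth+j)=(\vth+j-1)\hbar$.

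Take $j=-n-\alpha$. The coefficient of $\hbar^n$ in $\lambda$ kills the first two terms on the right of \eqref{cont}, and it kills the third if $w$ is big enough. On $\Pi$, the functions $h$ and $\delta$ generate an ideal of finite colength. So $\lambda$ descends to a continuous functional on $\End(N^\sharp)[\tau]$, where $N^\sharp$ is the cokernel of the limit of $\Phi$ over the ring of formal power series on $\Pi$ with coefficients in $\C^*$. This is an $f|_\Pi$-lattice with torsion free reduction.

The functional $\lambda$ vanishes on the summand of $\End(N^\sharp)$ on which $T$ is invertible, since $\lambda T=\hbar(\hbar\pa_\hbar+\alpha)\lambda$. So it is nonzero on the summand on which $T$ is topologically nilpotent.

All these data, together with $\alpha$ and $\kappa$, are defined over a countable subfield of $\C^*$. Embed this subfield in $\C$, fixing the Taylor coefficients of $f|_\Pi$. Proposition~\ref{exponent} gives $\alpha\in\kappa$. This is impossible, since $\alpha$ is an infinite integer.

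\subsection{End of the proof}
For almost all $\nu$ we now have a reflexive lattice on $B^0$, defined outside $Y'$ and an analytic subset of $B^0\setminus Y'$ of codimension at least three. It agrees with $N^\nu$ modulo $\hbar^{k_\nu-c_0-m-2}$. Applying (F3) twice extends it to $B^0$, and the operators and the relations \eqref{reg} extend with it. So (i) holds as soon as $\nu\ge c_0+m+2$. As (ii) also holds for almost all $\nu$, this contradicts the choice of the $N^\nu$. \qed

\section{The irregular case}\label{sec:irr}

In this section we prove Theorem~\ref{irregular}. We take $d=1$ and work with germs at $x=0$.

\begin{lem}\label{gevrey}
Let $W$ be a free $\cK$-module with operators $T,D$ and a $D$-stable lattice. Assume that $\vth$ is regular singular on the fibre at $x=0$. If $u\in\hK\otimes W$ is an eigenvector of $\vth$ with $Du=0$, then $u\in W$.
\end{lem}

\begin{proof}
The reflexive hull of the lattice is free. In a basis of it, $\hbar\pa_xu=Au$, where the coefficients of $x^m\hbar^n$ satisfy $|A_{m,n}|\le C^{m+n+1}n!$. We may assume that $u$ has no pole in $\hbar$. The usual recursion at a regular singularity gives $|u_{0,n}|\le C^{n+1}n!$, after enlarging $C$. From
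\[
(m+1)u_{m+1,n}=\sum A_{m',n'}u_{m-m',n+1-n'}
\]
we get $|u_{m,n}|\le C_1^m(2C)^{n+1}(m+n)!/m!$ by induction on $m$, for large $C_1$. Since $(m+n)!/m!\le2^{m+n}n!$, this is the required estimate.
\end{proof}

Put $z^4=\hbar$, $y=x/z$, and
\[
\varphi=\frac{x^3}{3z^4}-\frac{x^2}{2z^3}=\frac1z\Bigl(\frac{y^3}3-\frac{y^2}2\Bigr).
\]
Define $P=\sum p_nz^n$ and $Q=\sum(6n-1)p_nz^n$ by
\[
p_0=1,\qquad p_n=-\frac{(6n-5)(6n-7)}{6n}\,p_{n-1}.
\]
Then $|p_n|\ge n!/6$, and
\[
6zP'-P=Q,\qquad6z^2Q'+zQ=-(P+Q).
\]
Modulo the image of $\pa_y+\varphi_y$ we have $y^2\equiv y$, $y^3\equiv y-z$ and $y^4\equiv y-z-2zy$. So the two equations say that there is $P_1\in\C((z))[y]$ for which $z^{-1/2}e^\varphi\eta$ is closed, where $\eta=(P+Qy)\,dy+P_1\,dz$.

Let $V$ be free over $\hK[z]$ with basis $e_0,e_1$, and give it the integrable connection
\[
\nabla e_0=0,\qquad\nabla e_1=-\Bigl(d\varphi-\frac{dz}{2z}\Bigr)e_1+\eta\,e_0 .
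\]
For large $n$, the lattice spanned by $z^{-n}e_0$ and $e_1$ is stable under $T$ and $D$. By (F1), $V$ defines a holonomic $\hE_{\C^2}$-module, whose support has a single point $p$ over $x=0$. The fibre of $V$ at $x=0$ is regular singular.

Suppose that $V=\hK\otimes W$ for a convergent module $W$. Lemma~\ref{gevrey}, applied to $\End W$, shows that multiplication by $z$ preserves $W$. Applied to $W$, it shows that $e_0\in W$. Applied to the twist of $W/\cK[z]e_0$ by $e^\varphi$, it shows that $e_1+ue_0\in W$ for some $u\in\hK[z]$. Differentiating in $x$, we obtain
\begin{equation}\label{bad}
P/z+Qx/z^2+(\pa_x+\varphi_x)u\in\cK[z].
\end{equation}

The ring $\cK[z]$ consists of the series whose coefficient of $z^n$ is $O(C^nn!^{1/4})$ for some $C$. Modulo the image of $\pa_x+\varphi_x$ we have
\[
x^m\equiv zx^{m-1}-(m-2)z^4x^{m-3}\qquad(m\ge2).
\]
Iterating gives a projection of $\hK[z]$ onto $\C((z))\oplus\C((z))x$ which kills that image. In the projection of $x^m$, the coefficients of $z^n$ vanish unless $m\le n+1$, and they are at most $2^m(m+1)^{n/4}$ in absolute value. So the projection preserves $\cK[z]$. Applying it to \eqref{bad} gives $|p_n|=O(C^nn!^{1/4})$, a contradiction. \qed

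\section{Open problems}\label{sec:open}

Our proof gives no value for the constant in Theorem~\ref{finite}, and it uses the sheaf $\cF$ itself rather than its numerical invariants.

\begin{problem}
Find an explicit bound for $c$. Can it be chosen to depend only on $\La$, $U'$, the multiplicities of $\cF$ and the bound on the orders?
\end{problem}

In section~\ref{sec:irr} the divergence comes from a second critical value of $\varphi$, which grows like $\hbar^{-1/4}$. This suggests the following question.

\begin{problem}
Characterize the irregular holonomic $\hE_X$-modules which are locally convergent. Is there a sufficient condition in terms of the critical values of the differences of their exponential factors?
\end{problem}

\end{document}
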